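\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\begin{document}

\title[The Calder\'on Problem with Disjoint Data]{The Calder\'on Problem with Data on Disjoint Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Calder\'on problem in dimensions $n \geq 3$ when the Dirichlet data are supported in one open subset of the boundary and the Neumann data are measured on a disjoint one. If the closures of the two sets share a single point, at which one set satisfies a cone condition, we prove that these data determine a smooth Riemannian manifold and a smooth potential up to the natural gauge. An arbitrarily small gap can destroy uniqueness, even for potentials in the Euclidean ball. In the ball we locate the threshold: bounded potentials are determined if the convex hulls of the two sets meet, and are not determined if the hulls are a positive distance apart. On any manifold, two suitably placed pairs of separated sets suffice. The main tool is a unique continuation principle for the difference of two boundary maps. It needs no analyticity and applies to elliptic systems such as the Hodge Laplacian.
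\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{sec:intro}

The subject of this article is the Calder\'on problem in which inputs and measurements are confined to disjoint parts of the boundary. We begin with the scalar model. Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n$ with smooth boundary, and let $q$ be a potential such that $0$ is not a Dirichlet eigenvalue of $-\Delta_g+q$. The Dirichlet-to-Neumann map (DN map) is
\[
\Lambda_{g,q}\ph = (\partial_\nu u)\,dS_g, \qquad \text{where } (-\Delta_g+q)u = 0 \text{ in } M, \quad u|_{\partial M} = \ph .
\]
Given nonempty open sets $\Gamma_D,\Gamma_N \subset \partial M$, the partial data are
\begin{equation} \label{data}
\Lambda_{g,q}\ph|_{\Gamma_N} \quad \text{for all } \ph \in C_c^\infty(\Gamma_D).
\end{equation}
One would like to know for which $\Gamma_D$ and $\Gamma_N$ these data determine the coefficients. For full data the question goes back to Calder\'on \cite{C}. In dimensions $n \geq 3$, uniqueness is known in the following situations, among others:
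\begin{itemize}
\item $M \subset \R^n$ and $\Gamma_D = \Gamma_N = \partial M$ \cite{SU};
\item $M \subset \R^n$, and $\Gamma_D$, $\Gamma_N$ are neighbourhoods of the back and front faces defined by a limiting Carleman weight \cite{KSU}; Chung, Salo and Tzou \cite{CST} proved an analogue for the Hodge Laplacian with a matrix potential;
\item $M \subset \R^n$, $\Gamma_D = \Gamma_N$, and the rest of the boundary lies in a hyperplane or a sphere \cite{I};
\item $M$ is any smooth manifold and $\Gamma_D = \Gamma_N$ is any open set. This recent result is due to \cite{O} for the metric, and to \cite{CFKU} for the metric together with lower order terms.
\end{itemize}

The last result covers every case in which $\Gamma_D$ and $\Gamma_N$ overlap. What remains is the case of disjoint sets. It is natural in practice, since one avoids measuring on the electrodes that carry the input. It is also different in kind. The data \eqref{data} then come from a smooth part of the kernel of the DN map, so boundary determination is unavailable. One also cannot attach an exterior domain and compare Green functions there, because this involves the unmeasured diagonal blocks of the DN map. These are the first two steps in \cite{O}, \cite{CFKU}.

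Much less is known for disjoint sets. There is uniqueness in the plane when $\Gamma_D$ and $\Gamma_N$ consist of interlaced arcs \cite{IUY}, and for compactly supported potentials in a slab with data on opposite faces \cite{LiU}. If two operators are known to agree in a collar, equality of their DN maps spreads along the boundary by ordinary unique continuation; see \cite{DEHKN}. In the other direction, Daud\'e, Kamran and Nicoleau \cite{DKN1}, \cite{DKN2} found that disjoint data have an additional conformal gauge invariance. They reformulated the uniqueness question modulo this gauge, and gave counterexamples on cylinders with $\Gamma_D$ and $\Gamma_N$ on different ends. For the wave equation, Lassas and Oksanen \cite{LO} proved uniqueness when the closures of the two sets meet, and also for three sets measured in pairs; see \cite{Y} for recent work. Their methods use all frequencies. To our knowledge no comparable theorem was available at a fixed frequency for $n \geq 3$, even in the Euclidean ball.

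In this paper we prove such theorems. On an arbitrary smooth manifold one point of contact between $\Gamma_D$ and $\Gamma_N$ is enough, and the gauge of \cite{DKN2} is then the only obstruction. In particular the overlap between the front and back sets in \cite{KSU} is not needed for smooth potentials on a domain with connected boundary. Contact cannot be replaced by any small positive distance. In the ball, the condition that decides uniqueness for separated sets is whether their convex hulls meet.

The main new fact is that the difference of two boundary maps has a unique continuation property along the boundary as soon as it vanishes for some open set of sources, although neither map has any analytic regularity. The proof balances a quantitative Runge approximation, obtained by duality as in \cite{RS}, against H\"older stability for the Cauchy problem. This balance is the mechanism of the classical cross theorems for separately analytic and separately harmonic functions \cite{Si}, \cite{Z}. Its use in the Calder\'on problem, and the idea of a mixed Green kernel solving one equation in each variable, come from \cite{O}, \cite{CFKU}.

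The paper is organized as follows. Section \ref{sec:results} states the results and Section \ref{sec:notation} fixes notation. Section \ref{sec:smallness} contains the two quantitative estimates, and Section \ref{sec:continuation} derives the continuation principle from them. Section \ref{sec:manifolds} proves the uniqueness theorems on manifolds. In Section \ref{sec:cgo} we construct complex geometrical optics (CGO) solutions in the ball with poles at two boundary points, and Section \ref{sec:ball} uses them to prove the convex hull criterion.

\section{Statement of results} \label{sec:results}

Throughout, $n \geq 3$ and manifolds are smooth, compact and connected, with nonempty boundary. When we compare two $n$-manifolds $M_1$ and $M_2$, we fix a diffeomorphism between open subsets of their boundaries and call the common set $\Gamma$. If $M_1 = M_2$ this identification is the identity. Measurement sets are nonempty open subsets of $\Gamma$. We always assume that the DN maps are defined, and we write $\Lambda_j = \Lambda_{g_j,q_j}$. We say that \emph{the data agree on $(A,B)$} if
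\[
\Lambda_1\ph|_B = \Lambda_2\ph|_B \quad \text{for all } \ph \in C_c^\infty(A).
\]

A \emph{cone with vertex} $y \in \Gamma$ is a set which, in some chart of $\Gamma$ centred at $y$, consists of the points with $0<\abs{x'}<\rho$ and $x'/\abs{x'}$ in a nonempty open spherical cap. Two open sets \emph{touch} if one of them contains a cone whose vertex lies in the closure of the other. If one of the sets has Lipschitz boundary, this just means that their closures meet in $\Gamma$.

The triples $(M_j,g_j,q_j)$ are \emph{gauge equivalent relative to} $\Gamma' \subset \Gamma$ if there are a diffeomorphism $\Phi: M_1 \to M_2$ and a positive $c \in C^\infty(M_1)$ with
\begin{equation} \label{gauge}
\Phi^* g_2 = c^{\frac{4}{n-2}} g_1, \qquad \Phi^* q_2 = c^{-\frac{n+2}{n-2}}(-\Delta_{g_1}+q_1)c,
\end{equation}
and such that $\Phi = \mathrm{id}$ and $c=1$ on $\Gamma'$.

\begin{theorem} \label{thm:touch}
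Let $g_j$ be smooth metrics and $q_j$ smooth real potentials on $M_j$, $j=1,2$. Let $\Gamma_D$ and $\Gamma_N$ be disjoint open sets that touch. Then the data agree on $(\Gamma_D,\Gamma_N)$ if and only if the triples $(M_j,g_j,q_j)$ are gauge equivalent relative to $\Gamma_D \cup \Gamma_N$. If the data agree and $(M_1,g_1) = (M_2,g_2)$, then $q_1 = q_2$.
\end{theorem}

For example, suppose that $\Gamma = \partial M_1$ is connected, that $\Gamma_D$ is any open set which is not dense, and that $\Gamma_N = \Gamma \setminus \overline{\Gamma_D}$. These sets touch, since some small geodesic ball in $\Gamma_N$ has a boundary point in $\overline{\Gamma_D}$. If also $q_1 = q_2 = 0$, then $c$ is harmonic with boundary value $1$, so $\Phi$ is an isometry.

The next result allows several experiments, in each of which the source and the receiver may be far apart.

\begin{theorem} \label{thm:several}
Suppose that the data agree on each member of a family $(A_i,B_i)_{i \in I}$ of pairs of disjoint open sets. Suppose also that for some $i$, both $A_i$ and $B_i$ meet the same connected component $\Gamma_0$ of $\bigcup_{k \in I} (A_k \cup B_k)$.
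\begin{enumerate}
\item[(a)] If the $g_j$ and $q_j$ are smooth and real, the triples are gauge equivalent relative to $\Gamma_0$.
\item[(b)] If $(M_1,g_1) = (M_2,g_2)$ and $q_j \in L^\infty(M_1)$, then $q_1 = q_2$.
\end{enumerate}
\end{theorem}

Thus two experiments suffice on every manifold: take $B_1$ connected, $A_1$ anywhere outside it, and $A_2$, $B_2$ any two disjoint balls in $B_1$. If the boundary is connected, it is also enough to measure each of a family of sources covering the boundary on one arbitrarily small receiver of its own.

For one experiment with separated sets the answer depends on the geometry. Let $\Ball$ be the open unit ball of $\R^n$ with the Euclidean metric.

\begin{theorem} \label{thm:ball}
Let $\Gamma_D, \Gamma_N \subset \partial \Ball$ be nonempty open sets.
\begin{enumerate}
\item[(a)] Suppose that the convex hulls of $\Gamma_D$ and $\Gamma_N$ meet. If $q_1,q_2 \in L^\infty(\Ball)$ and the data agree on $(\Gamma_D,\Gamma_N)$, then $q_1 = q_2$.
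\item[(b)] If the convex hulls are a positive distance apart, there are distinct nonnegative $q_1,q_2 \in C^\infty(\overline{\Ball})$ whose data agree on $(\Gamma_D,\Gamma_N)$.
\item[(c)] Let $\Gamma_1,\Gamma_2,\Gamma_3 \subset \partial\Ball$ be any disjoint nonempty open sets. If $q_1,q_2 \in L^\infty(\Ball)$ and the data agree on $(\Gamma_i,\Gamma_k)$ for all $i<k$, then $q_1 = q_2$.
\end{enumerate}
\end{theorem}

Part (a) applies, for instance, when $\Gamma_D$ and $\Gamma_N$ are arbitrarily small neighbourhoods of the endpoints of two crossing chords. Part (b) applies to two caps which cover the sphere except for an arbitrarily thin band. Hence neither the contact in Theorem \ref{thm:touch} nor the connectedness in Theorem \ref{thm:several} can be dropped. For two spherical caps and smooth potentials, uniqueness holds if and only if the closed caps meet.

We do not settle every configuration. In the ball, Theorem \ref{thm:ball} omits the borderline case of disjoint hulls at distance zero, and Theorem \ref{thm:touch} covers only part of it. On a general manifold we have no criterion for a single pair of sets at positive distance.

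The method also applies to systems. Let $-\Delta = d\delta+\delta d$ be the Hodge Laplacian on graded forms, let $Q$ be an endomorphism of $\Lambda M$, and let $t$ be the tangential trace. As in \cite{CST}, the relative-to-absolute map is
\[
N^{RA}_Q: (tu,t\delta u) \mapsto (t{*u},t\delta {*u}), \qquad (-\Delta+Q)u = 0,
\]
and the absolute-to-relative map $N^{AR}_Q$ goes the other way.

\begin{theorem} \label{thm:hodge}
Let $M$ be a bounded smooth domain in $\R^n$, or a three dimensional admissible manifold with conformal factor $1$ in the sense of \cite{CST}, and let $\partial M$ be connected. Let $\Gamma_D$ and $\Gamma_N$ be disjoint connected open sets with Lipschitz boundary whose closures cover $\partial M$. Let $Q_1$, $Q_2$ be smooth Hermitian endomorphisms of $\Lambda M$ for which $N^{RA}_{Q_j}$ are defined. If $N^{RA}_{Q_1}$ and $N^{RA}_{Q_2}$ agree on $\Gamma_N$ for all smooth data supported in $\Gamma_D$, then $Q_1 = Q_2$. The same holds for $N^{AR}$.
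\end{theorem}

Here the two sets need have no relation to a Carleman weight.

Theorems \ref{thm:touch}, \ref{thm:several} and \ref{thm:hodge} rest on one continuation principle. To state it, we define a \emph{Laplace type system} on $(M,g)$ to consist of the following:
\begin{itemize}
\item a Hermitian vector bundle $E$ with a smooth unitary connection $\nabla$, and an operator $P = \nabla^*\nabla+Q$ with $Q \in L^\infty(M,\mathrm{End}\,E)$;
\item a smooth orthogonal projection $\Pi$ of $E|_{\partial M}$ and a smooth Hermitian endomorphism $S = (1-\Pi)S(1-\Pi)$, which give the boundary operators
\[
\cB u = \Pi u + (1-\Pi)(\nabla_\nu+S)u, \qquad \cN u = \Pi\nabla_\nu u - (1-\Pi)u.
\]
\end{itemize}
We assume that $Pu=0$, $\cB u = 0$ has only the zero solution. For smooth $\ph$ let $u^\ph \in H^2(M,E)$ solve $Pu = 0$, $\cB u = \ph$, and put $\Lambda\ph = (\cN u^\ph)\,dS$. The DN map is the scalar case with $\Pi = 1$.

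Given two such systems, we assume that their bundles are unitarily identified over $\Gamma$ in such a way that $\Pi_1 = \Pi_2$. Let
\[
Z \sub\!\subset\!\relax
\]
\vspace{-3\baselineskip}

\noindent\phantom{.}

\[
Z \subset (\Gamma\times\Gamma) \setminus \diag
\]
be the union of all products $A\times B$ of disjoint open sets such that the data agree on $(A,B)$. Let $Z_D$ and $Z_N$ be the projections of $Z$ to the first and second factor.

\begin{theorem} \label{thm:ucp}
The following holds for any two Laplace type systems.
\begin{enumerate}
\item[(a)] The set $Z$ is a union of connected components of $(Z_D\times Z_N)\setminus\diag$.
\item[(b)] Suppose that $Q_1$ and $Q_2$ are smooth. Let $A$ and $B$ be disjoint open sets such that $A\times B$ and $B\times A$ lie in $Z$. If $B$ is connected and contains a cone whose vertex lies in $\overline{A}$, then $(B\times B)\setminus\diag \subset Z$.
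\end{enumerate}
\end{theorem}

We end with an outline of the proofs. Suppose that the data agree on $(A,B)$, and that $B$ contains a cone with vertex $y$. A local solution of the first system near $y$ can be approximated by solutions with data in $A$, at a cost polynomial in the accuracy. We insert the same data in the second system. The Cauchy problem from the cone is H\"older stable, with an exponent that tends to $1$ in small \emph{full} neighbourhoods of $y$. Hence the new solutions converge near $y$. This realizes $(\Lambda_1-\Lambda_2)\ph$ locally as the Neumann data of a solution of a homogeneous elliptic boundary problem, and Theorem \ref{thm:ucp} follows from weak and strong unique continuation.

Theorems \ref{thm:touch} and \ref{thm:several} are then reduced to the theorem of \cite{O}, \cite{CFKU} for coinciding sets, which is available in preprint form and is quoted as Theorem \ref{thm:cfku} below. Theorem \ref{thm:hodge} is reduced to \cite{CST}. Theorem \ref{thm:ball} uses no earlier uniqueness result. There, each pair of points in $\Gamma_D\times\Gamma_N$ gives a limiting Carleman weight and continues the mixed Green kernel to half of $\Ball\times\Ball$. The convex hull condition ensures that these halves cover the complement of the diagonal.

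\section{Notation and identities} \label{sec:notation}

Fix a Laplace type system. Its adjoint is the system with $Q$ replaced by $Q^*$. Green's formula reads
\begin{equation} \label{green}
(Pu|v)_M - (u|P^*v)_M = (\cB u|\cN v)_{\partial M} - (\cN u|\cB v)_{\partial M}.
\end{equation}
So the boundary map of the adjoint system is the adjoint of $\Lambda$, and passing to the adjoints of two systems interchanges the two factors of $Z$. The set $Z$ is symmetric if the $Q_j$ are Hermitian. It is also symmetric for scalar Schr\"odinger operators with complex potentials, by the bilinear form of \eqref{green}. If $A\times B \subset Z$, a partition of unity shows that the data agree on $(A,B)$.

Let $\cH$ be the space of sections $f$ of $E|_{\partial M}$ with $\Pi f \in H^{1/2}$ and $(1-\Pi)f \in H^{3/2}$. Then $\cN: H^2(M) \to \cH$ is bounded. For $F \in L^2(M)$ let $v_F \in H^2(M)$ solve $P^*v_F = F$, $\cB v_F = 0$. By \eqref{green},
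\begin{equation} \label{duality}
(u^\ph|F)_M = -(\ph|\cN v_F)_{\partial M}, \qquad \text{and hence} \qquad \norm{u^\ph}_{L^2(M)} \lesssim \norm{\ph}_{\cH^*}.
\end{equation}

If $O \subset M$ is relatively open, a \emph{solution in} $O$ is a section $u \in H^2_{\rm loc}(O)$ with $Pu=0$ in $O$ and $\cB u=0$ on $O\cap\partial M$. By elliptic regularity, its $H^2$ norm on a compact subset of $O$ is bounded by $\norm{u}_{L^2(O)}$. It is smooth up to the boundary if $Q$ is smooth.

At $y \in \partial M$ we use boundary normal coordinates $(x',x_n)$ with $y=0$, $x_n \geq 0$ and $g_{jk}(0) = \delta_{jk}$. We write $D_r = \{\abs{x}<r,\ x_n \geq 0\}$.

A solution in $D_r$ can be reflected, as follows. Use a frame which is adapted to $\Pi$ and parallel along normal geodesics, and extend $\Pi$ and $S$ independently of $x_n$. On $x_n=0$ the section $\Pi u$ vanishes, and $e^{-x_nS}(1-\Pi)u$ has zero normal derivative. Extend the former oddly, the latter evenly, and the metric evenly. We obtain a Lipschitz metric and a vector valued function $U \in H^2_{\rm loc}(\{\abs{x}<r\})$ with
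\begin{equation} \label{ineq}
\abs{g^{jk}\partial_j\partial_k U} \leq C(\abs{U}+\abs{\nabla U}).
\end{equation}

We need two classical facts about a uniformly elliptic Lipschitz metric. The first is the Carleman estimate \cite[Sections 28.2--28.3]{H}. Let $\psi$ be smooth, with $d\psi \neq 0$ on a compact set $K$. Let $\phi = e^{\lambda\psi}$, where $\lambda$ is large in terms of $\psi$ and the ellipticity and Lipschitz constants. Then
\begin{equation} \label{carleman}
\tau^{3/2}\norm{e^{\tau\phi}U}_{L^2} + \tau^{1/2}\norm{e^{\tau\phi}\nabla U}_{L^2} \lesssim \norm{e^{\tau\phi}g^{jk}\partial_j\partial_kU}_{L^2}
\end{equation}
for large $\tau$ and all $U \in H^2$ supported in $K$. The second is strong unique continuation: a solution of \eqref{ineq} in a connected set which vanishes to infinite order at one point is zero \cite{AKS}, \cite[Section 17.2]{H}. Both hold for vector valued $U$, since the principal part is scalar. In particular, a solution in a connected set $O$ is zero if $\cN u$ vanishes on a nonempty open subset of $O\cap\partial M$. We call this \emph{Cauchy uniqueness}.

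\section{Propagation of smallness and Runge approximation} \label{sec:smallness}

The first lemma is the usual H\"older stability estimate for the Cauchy problem. We recall the proof because we need to know what the exponent depends on.

\begin{lemma} \label{lem:holder}
Let $O \subset M$ be connected and relatively open, let $K \subset O$ be compact, and let $0 \neq \chi \in C_c^\infty(O\cap\partial M)$. There are $\theta \in (0,1)$ and $C$ such that every solution in $O$ satisfies
\begin{equation} \label{holder}
\norm{u}_{L^2(K)} \leq C\norm{\chi\cN u}_{\cH}^{\theta}\,\norm{u}_{L^2(O)}^{1-\theta}.
\end{equation}
If $O = D_{2\rho}$, $K = \overline{D_\rho}$ and $\chi = \chi_1(\,\cdot\,/\rho)$ for a fixed $\chi_1$, then $\theta$ can be chosen independently of small $\rho$.
\end{lemma}

\begin{proof}
Put $a = \norm{\chi\cN u}_\cH$ and $m = \norm{u}_{L^2(O)}$, so that $a \lesssim m$. Take coordinates at a boundary point where $\chi \neq 0$. Since $\cB u=0$, the Cauchy data of $u$ near this point have norm $\lesssim a$ in $H^{3/2}\times H^{1/2}$. Choose $\ell$ with the same Cauchy data there and $\norm{\ell}_{H^2} \lesssim a$.

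Let $\eta$ be a cutoff with small support which equals $1$ near the origin. The extension of $\eta(u-\ell)$ by zero to $x_n<0$ is in $H^2$. We apply \eqref{carleman} to it with $\psi = -x_n-\abs{x'}^2$, and absorb the lower order terms. In $x_n \geq 0$ we have $\phi \leq 1$, and $\phi \leq 1-2\gamma$ on $\supp d\eta$ for some $\gamma>0$. On a small half ball $O_1$ we have $\eta=1$ and $\phi \geq 1-\gamma$. Therefore
\[
\norm{u}_{L^2(O_1)} \lesssim e^{\gamma\tau}a + e^{-\gamma\tau}m
\]
for large $\tau$. Optimizing in $\tau$ gives $\norm{u}_{L^2(O_1)} \lesssim (am)^{1/2}$.

The same argument on annuli, with $\psi = -\abs{x}^2$, gives the three ball inequality for \eqref{ineq}. By reflection it is also available for balls that meet $\partial M$. Finitely many chains of balls leading from $O_1$ to the points of $K$ now give \eqref{holder}.

The exponent is determined by the balls and the weights, while the lower order terms affect only the constant. In the last assertion, dilate by $1/\rho$. The sets become fixed and the metrics $g_{jk}(\rho x)$ are uniformly elliptic and uniformly Lipschitz. So the same balls and weights serve for all small $\rho$.
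\end{proof}

By using many scales we can bring the exponent close to $1$ in a full neighbourhood of the vertex of a cone.

\begin{lemma} \label{lem:cone}
Let $B \subset \partial M$ be a cone with vertex $y$, let $O$ be a neighbourhood of $y$ in $M$, and let $\delta_0>0$. There are a half ball $D \subset O$ centred at $y$, a function $\chi \in C_c^\infty(B\cap O)$ and $\delta \in (0,\delta_0)$ such that every solution in $O$ satisfies
\[
\norm{u}_{L^2(D)} \lesssim \norm{\chi\cN u}_\cH^{1-\delta}\,\norm{u}_{L^2(O)}^{\delta}.
\]
\end{lemma}

\begin{proof}
Choose $\chi_1 \neq 0$ supported in $\{\abs{x'}<1\}$ so that $\chi_1(\,\cdot\,/\rho) \in C_c^\infty(B)$ for all small $\rho$. Let $\theta$ be the corresponding exponent in Lemma \ref{lem:holder}. Fix $J$ with $\delta = (1-\theta)^J<\delta_0$, and put $\rho_j = 2^{-j}\rho_0$ with $\rho_0$ small. Let $\chi \in C_c^\infty(B\cap O)$ equal $1$ on the supports of $\chi_1(\,\cdot\,/\rho_j)$, $1 \leq j \leq J$. Then
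\[
\norm{u}_{L^2(D_{\rho_j})} \leq C_j\norm{\chi\cN u}_\cH^\theta\,\norm{u}_{L^2(D_{\rho_{j-1}})}^{1-\theta}, \qquad 1 \leq j \leq J.
\]
Combining these $J$ inequalities proves the lemma with $D = D_{\rho_J}$.
\end{proof}

Next we approximate local solutions at polynomial cost, following the duality argument in \cite{RS}.

\begin{lemma} \label{lem:runge}
Let $A \subset \partial M$ be nonempty and open, let $y \in \partial M\setminus\overline{A}$, and let $u$ be a solution near $y$. For each small $r$ there are $\mu, C>0$ with the following property. For every $\eps \in (0,1)$ there is $\ph \in C_c^\infty(A)$ with
\[
\norm{u-u^\ph}_{L^2(D_r)} \leq 2\eps, \qquad \norm{\ph}_{\cH^*} \leq C\eps^{-\mu}.
\]
\end{lemma}

\begin{proof}
Take $r$ so small that $u$ is a solution in $D_{4r}$, this half ball misses $A$, and $O = M\setminus\overline{D_r}$ is connected. Let $\eta \in C_c^\infty(D_{3r})$ be a function of $\abs{x}$ which equals $1$ on $D_{2r}$. Then $\cB(\eta u)=0$, and $P(\eta u)$ is supported in $K = \overline{D_{3r}}\setminus D_{2r}$. Fix a real $\chi \in C_c^\infty(A)$, $\chi \neq 0$.

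Let $F \in L^2(D_r)$, extended by zero. Then $v_F$ is a solution of the adjoint system in $O$. By \eqref{green} and Lemma \ref{lem:holder},
\[
\abs{(u|F)} = \abs{(P(\eta u)|v_F)} \lesssim \norm{v_F}_{L^2(K)} \lesssim \norm{\chi\cN v_F}_\cH^\theta\,\norm{F}_{L^2}^{1-\theta}.
\]
With $\mu = (1-\theta)/\theta$, Young's inequality gives
\[
\abs{(u|F)} \leq \eps\norm{F}_{L^2} + C\eps^{-\mu}\norm{\chi\cN v_F}_\cH.
\]
By the Hahn--Banach theorem there are $e \in L^2(D_r)$ and $f \in \cH^*$, of norms at most $\eps$ and $C\eps^{-\mu}$, such that
\[
(u|F) = (e|F) + (\chi f|\cN v_F)_{\partial M} \quad \text{for all } F.
\]
Take $\ph \in C_c^\infty(A)$ close enough to $-\chi f$ in $\cH^*$, and use \eqref{duality}.
\end{proof}

\section{Continuation of the boundary maps} \label{sec:continuation}

We now consider two systems, and write $R = \Lambda_1-\Lambda_2$.

\begin{prop} \label{prop:transfer}
Suppose that $A\times B \subset Z$, where $A$ is nonempty and open and $B$ is an open set containing a cone with vertex $y$. Let $\ph \in C_c^\infty(\Gamma\setminus\{y\})$. Then there is a solution $h$ of the second system, in a half ball centred at $y$, such that
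\[
(\cN_2h)\,dS_2 = R\ph \quad \text{on } B \text{ near } y.
\]
\end{prop}

The vertex $y$ may or may not belong to $B$. Note that $\ph$ has no relation to $A$.

\begin{proof}
Shrinking $A$, we may assume that $\overline{A}$ is a compact subset of $\Gamma\setminus\{y\}$. The section $u_1^\ph$ is a solution of the first system near $y$. Lemma \ref{lem:runge} gives a half ball $D_r \subset M_1$, a number $\mu$, and $\ph_k \in C_c^\infty(A)$ with
\[
\norm{u_1^\ph-u_1^{\ph_k}}_{L^2(D_r)} \lesssim 2^{-k}, \qquad \norm{\ph_k}_{\cH^*} \lesssim 2^{k\mu}.
\]
Let $O$ be a neighbourhood of $y$ in $M_2$ such that $O\cap\partial M_2$ lies in $(D_r\cap\Gamma)\setminus\overline{A}$. Then $w_k = u_2^{\ph_{k+1}}-u_2^{\ph_k}$ is a solution of the second system in $O$, and $\norm{w_k}_{L^2(M_2)} \lesssim 2^{k\mu}$ by \eqref{duality}.

Apply Lemma \ref{lem:cone} to the second system with $\delta_0 = 1/(1+\mu)$, to obtain $D$, $\chi$ and $\delta$. Since the data agree on $(A,B)$, elliptic regularity for the first system gives
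\[
\norm{\chi\cN_2w_k}_\cH \lesssim \norm{\chi\cN_1(u_1^{\ph_{k+1}}-u_1^{\ph_k})}_\cH \lesssim 2^{-k}.
\]
Consequently
\[
\norm{w_k}_{L^2(D)} \lesssim 2^{-k(1-\delta)}\,2^{k\mu\delta},
\]
which is summable. So $u_2^{\ph_k}$ converges in $L^2(D)$, and therefore in $H^2_{\rm loc}(D)$, to a solution $w$. On $B\cap D$ we have
\[
(\cN_2w)\,dS_2 = \lim_k\Lambda_2\ph_k = \lim_k\Lambda_1\ph_k = \Lambda_1\ph.
\]
Near $y$ the section $h = w-u_2^\ph$ has the required properties.
\end{proof}

\begin{lemma} \label{lem:weak}
Let $B \subset Z_N$ be open and connected, and let $\ph \in C_c^\infty(\Gamma)$ have support disjoint from $B$. If $R\ph$ vanishes on a nonempty open subset of $B$, then it vanishes on $B$.
\end{lemma}

\begin{proof}
Let $B'$ be the set of points of $B$ near which $R\ph$ vanishes. It is open and nonempty. Suppose that $y \in B\cap\overline{B'}$. Since $y \in Z_N$, Proposition \ref{prop:transfer} applies with a full neighbourhood of $y$ as the receiving set. So $R\ph = (\cN_2h)\,dS_2$ near $y$, for a solution $h$ in a half ball. This half ball meets $B'$, so $h=0$ by Cauchy uniqueness. Thus $y \in B'$, and $B'=B$.
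\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ucp}]
(a) Each point of $(Z_D\times Z_N)\setminus\diag$ has a neighbourhood $A\times B$, where $A \subset Z_D$ and $B \subset Z_N$ are disjoint and connected. It suffices to show that $A\times B \subset Z$ if $A\times B$ meets $Z$.

In that case $A'\times B' \subset Z$ for some nonempty open $A' \subset A$ and $B' \subset B$. Lemma \ref{lem:weak} gives $A'\times B \subset Z$. So $R^*\psi$ vanishes on $A'$ for every $\psi \in C_c^\infty(B)$. By Lemma \ref{lem:weak} for the adjoint systems, $R^*\psi$ vanishes on $A$. This means that $A\times B \subset Z$.

(b) Let $y \in \overline{A}$ be the vertex, and note that $y \notin B$. Let $\ph$ be supported in a small closed coordinate ball $B_0 \subset B$. Since $A\times B \subset Z$, Proposition \ref{prop:transfer} gives a solution $h$ near $y$ with $(\cN_2h)\,dS_2 = R\ph$ on $B$.

Both sides of this identity are smooth in a full boundary neighbourhood of $y$. They agree on an open set whose closure contains $y$, so they have the same Taylor series at $y$. On the other hand $R\ph = 0$ on $A$, because $B\times A \subset Z$. Since $y \in \overline{A}$, this Taylor series is zero.

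Together with $\cB_2h=0$, this shows that the Cauchy data of $h$ vanish to infinite order at $y$. The equation expresses $\partial_n^2h$ through tangential derivatives of $h$ and $\partial_nh$, so by induction all derivatives of $h$ vanish at $y$. Reflection and strong unique continuation give $h=0$. Hence $R\ph = 0$ on $B$ near $y$. The set $B\setminus B_0$ is connected because $n-1 \geq 2$, so $R\ph=0$ there by Lemma \ref{lem:weak}. Since $B_0$ was arbitrary, the result follows.
\end{proof}

\section{Uniqueness on manifolds} \label{sec:manifolds}

Theorem \ref{thm:ucp} gives no information on the diagonal. When only the potentials differ, none is needed.

\begin{lemma} \label{lem:diag}
Suppose that two Laplace type systems differ only in $Q$. If $\Gamma'$ is open and $(\Gamma'\times\Gamma')\setminus\diag \subset Z$, then the data agree on $(\Gamma',\Gamma')$.
\end{lemma}

\begin{proof}
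The difference $w = u_1^\ph-u_2^\ph$ satisfies $P_2w = (Q_2-Q_1)u_1^\ph$ and $\cB w=0$. By \eqref{duality}, $R$ is therefore bounded from $L^2(\partial M)$ to $\cH$, and so to $L^s(\partial M)$ for some $s>2$.

Let $\ph,\psi \in C_c^\infty(\Gamma')$ be supported in one chart, and cover their supports by cubes $I_k \subset \Gamma'$ from a grid of side $\eps$. By hypothesis and $L^2$ continuity, $(R(1_{I_k}\ph)|1_{I_l}\psi) = 0$ for $k \neq l$. H\"older's inequality gives
\[
\abs{(R\ph|\psi)} \lesssim \eps^{(n-1)(\frac12-\frac1s)}\sum_k\norm{\ph}_{L^2(I_k)}\norm{\psi}_{L^2(I_k)},
\]
which tends to zero with $\eps$. A partition of unity completes the proof.
\end{proof}

We quote the theorem for coinciding sets. It is the case of zero magnetic potential in \cite[Theorem 1.1 and Corollary 1.6]{CFKU}. The case $q_j=0$, $M_1=M_2$ of part (a) is due to \cite{O}.

\begin{theorem}[\cite{CFKU}] \label{thm:cfku}
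Suppose that the data of $(M_j,g_j,q_j)$ agree on $(\Gamma',\Gamma')$ for a nonempty open set $\Gamma'$.
\begin{enumerate}
\item[(a)] If the $g_j$ and $q_j$ are smooth, the triples are gauge equivalent relative to $\Gamma'$, with $\partial_\nu c=0$ on $\Gamma'$.
\item[(b)] If $(M_1,g_1) = (M_2,g_2)$ and $q_j \in L^\infty$, then $q_1=q_2$.
\end{enumerate}
\end{theorem}

If \eqref{gauge} holds, then $v$ solves the second equation exactly when $c\,\Phi^*v$ solves the first. For smooth $\ph$ on $\partial M_2$ this gives
\begin{equation} \label{gaugeDN}
\Phi^*(\Lambda_2\ph) = c\,\Lambda_1(c\,\Phi^*\ph) - c\,(\partial_\nu c)(\Phi^*\ph)\,dS_1.
\end{equation}
The last term is local, so disjoint data do not see it.

\begin{prop} \label{prop:gauge}
Let $g_j$ and $q_j$ be smooth and real. Suppose that $Z$ contains $(\Gamma_0\times\Gamma_0)\setminus\diag$ for a nonempty open set $\Gamma_0$. Then there are $\Phi$ and $c$ satisfying \eqref{gauge} with the following property. If $\Sigma$ is the largest open subset of $\Gamma$ on which $\Phi = \mathrm{id}$ and $c=1$, then $\Gamma_0 \subset \Sigma$, and
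\begin{equation} \label{spread}
x \in \Sigma, \ (x,y) \in Z \quad \Longrightarrow \quad y \in \Sigma.
\end{equation}
\end{prop}

\begin{proof}
Each $\Lambda_j$ is a classical pseudodifferential operator with principal symbol $\abs{\xi}_{g_j}dS_j$ \cite{LeeU}. On $\Gamma_0$ the kernel of $R$ is supported on the diagonal, so there $R$ is a differential operator of order at most one. Its symbol of order one is both linear and even in $\xi$, hence zero. So $R\ph = b\ph\,dS_1$ on $\Gamma_0$ for $\ph \in C_c^\infty(\Gamma_0)$, with $b$ smooth and real.

Choose a nonempty open $\Gamma' \Subset \Gamma_0$ and a positive $c_0 \in C^\infty(M_1)$ with $c_0=1$ on $\partial M_1$ and $\partial_\nu c_0 = b$ on $\Gamma'$. Transform the first triple by \eqref{gauge} with the factor $c_0$. By \eqref{gaugeDN}, its data then agree with those of the second triple on $(\Gamma',\Gamma')$. Apply Theorem \ref{thm:cfku}(a) and compose the two gauge transformations. This gives \eqref{gauge} with $\Gamma' \subset \Sigma$.

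To prove \eqref{spread}, suppose that $A\times B \subset Z$ with $A \subset \Sigma$. Let $y \in B$ and $y' = \Phi^{-1}(y) \in \partial M_1$. Neither point lies in $A$. By \eqref{gaugeDN} and the equality of the data, there is $a>0$ such that
\[
\partial_\nu u_1^\ph(y) = a\,\partial_\nu u_1^\ph(y') \quad \text{for all } \ph \in C_c^\infty(A).
\]
Since $\Lambda_1$ is symmetric, the solution of the first equation with Dirichlet data $\delta_y-a\delta_{y'}$ has zero Cauchy data on $A$. It therefore vanishes, so $y'=y$ and $a=1$. Thus $\Phi = \mathrm{id}$ on $B$. Now \eqref{gaugeDN} shows that $a = c(y)$, so $c=1$ on $B$. This proves \eqref{spread}. Taking $x \in \Gamma'$ in \eqref{spread} gives $\Gamma_0 \subset \Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:touch}]
Gauge equivalence implies that the data agree, by \eqref{gaugeDN}. Conversely, suppose that they agree. Since $Z$ is symmetric, it contains both $\Gamma_D\times\Gamma_N$ and $\Gamma_N\times\Gamma_D$, and we may assume that the cone lies in $\Gamma_N$. Let $\Gamma_0$ be the component of $\Gamma_N$ containing it. Theorem \ref{thm:ucp}(b) gives $(\Gamma_0\times\Gamma_0)\setminus\diag \subset Z$.

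Now apply Proposition \ref{prop:gauge}. By \eqref{spread} we get first $\Gamma_D \subset \Sigma$ and then $\Gamma_N \subset \Sigma$. If the Riemannian manifolds coincide, Lemma \ref{lem:diag} and Theorem \ref{thm:cfku}(b) give $q_1=q_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:several}]
By symmetry, $Z_D = Z_N$ contains all the sets $A_k$ and $B_k$, and so it contains $\Gamma_0$. The set $(\Gamma_0\times\Gamma_0)\setminus\diag$ is connected, since the diagonal has codimension at least two. It meets $Z$, so it lies in $Z$ by Theorem \ref{thm:ucp}(a). Part (a) follows from Proposition \ref{prop:gauge}, and part (b) from Lemma \ref{lem:diag} and Theorem \ref{thm:cfku}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
By the Weitzenb\"ock formula, $-\Delta+Q_j$ is $\nabla^*\nabla$ plus a smooth Hermitian endomorphism. Let $\Pi$ be the projection onto tangential forms. With $N=-\nu$, and with $d'$, $\delta'$ the operators of $\partial M$, we have by \cite[Lemmas 3.3 and 3.4]{CST}
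\[
t\delta u = \delta'tu - ti_N\nabla_Nu + S_1ti_Nu, \qquad ti_Ndu = t\nabla_Nu + S_2tu - d'ti_Nu.
\]
Here $S_1$ and $S_2$ are Hermitian endomorphisms built from the shape operator.

For a suitable $S$, the first identity shows that $(tu,t\delta u)$ and $\cB u$ are obtained from each other by differential operators on $\partial M$. The second shows that if $\cB w=0$, then $(t{*w},t\delta{*w})$ vanishes on an open set exactly when $\cN w$ does. Applying this to $w = u_1^\ph-u_2^\ph$, we see that the hypothesis means $\Gamma_D\times\Gamma_N \subset Z$.

The set $Z$ is symmetric, and the two closures meet because $\partial M$ is connected. Theorem \ref{thm:ucp}(b) applies with $B = \Gamma_D$ and with $B = \Gamma_N$. So $Z$ is dense in $\partial M\times\partial M$. The kernel of $R$ is smooth off the diagonal, and hence vanishes there. Lemma \ref{lem:diag} gives $R=0$, so the full maps $N^{RA}_{Q_j}$ are equal. On the manifolds in question, the full map determines a continuous potential \cite[Theorems 2.1 and 2.3]{CST}. The statement for $N^{AR}$ follows by conjugating with the Hodge star.
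\end{proof}

\section{Complex geometrical optics solutions} \label{sec:cgo}

In this section $M = \overline{\Ball}$ and $q_j \in L^\infty(\Ball)$. We assume that the data agree on $(\Gamma_D,\Gamma_N)$, where the two sets need not be disjoint. Let $G_j(y,x)$ be the Dirichlet Green function of $-\Delta+q_j$. Off the diagonal, $\Lambda_j$ has the kernel $-\partial_{\nu_y}\partial_{\nu_x}G_j(y,x)$.

Fix distinct points $p \in \Gamma_D$ and $p' \in \Gamma_N$, and put
\[
t(x) = t_{p,p'}(x) = \log\frac{\abs{x-p}}{\abs{x-p'}}, \qquad x \in \cC = \overline{\Ball}\setminus\{p,p'\}.
\]
Our goal is the following mixed Green kernel.

\begin{prop} \label{prop:kernel}
On $\{(y,x) \in \cC\times\cC : t(x)<t(y)\}$ there is a function $K = K_{p,p'}$, continuous together with its derivatives of order at most one in each variable, with the following properties.
\begin{enumerate}
\item[(i)] $(-\Delta_y+q_2(y))K = 0$ and $(-\Delta_x+q_1(x))K=0$. Moreover $K=0$ if $x$ or $y$ lies on $\partial\Ball$.
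\item[(ii)] $\partial_{\nu_y}K = \partial_{\nu_y}G_1$ when $y \in \Gamma_N$.
\item[(iii)] $\partial_{\nu_x}K = \partial_{\nu_x}G_2$ when $x \in \Gamma_D$.
\item[(iv)] For $x$ and $y$ in a compact subset of $\cC$,
\[
\abs{K(y,x)-G_1(y,x)} \lesssim (t(y)-t(x))^{\frac52-n}.
\]
\end{enumerate}
\end{prop}

\vspace{6pt}

\noindent \ref{sec:cgo}.1. {\bf The cylinder.} Apply a M\"obius transformation sending $p$ to $0$ and $p'$ to $\infty$, and take polar coordinates. This identifies $\cC$ with $\R_t\times S^{n-1}_+$, where $S^{n-1}_+$ is a closed hemisphere. The Euclidean metric becomes $\omega^2(dt^2+d\theta^2)$, with
\[
\omega = \abs{x-p}\abs{x-p'}/\abs{p-p'} \lesssim e^{-\abs{t}}.
\]
After we multiply functions by $\omega^{(n-2)/2}$, the equations become $P_ju=0$, where
\[
P_j = P_0+V_j, \qquad P_0 = -\partial_t^2-\Delta_\theta+\tfrac{(n-2)^2}{4}, \qquad V_j = \omega^2q_j = O(e^{-2\abs{t}}).
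\]
We work on the cylinder, with its product metric and the bilinear pairing, and put $W = V_1-V_2$. The set $\Gamma_D$ contains all of $\partial\cC$ near $t=-\infty$, and $\Gamma_N$ contains all of $\partial\cC$ near $t=+\infty$.

Let $\cK = \{\frac n2,\frac n2+1,\ldots\}$. For $\kappa \in \cK$ let $\cY_\kappa \subset L^2(S^{n-1}_+)$ be the space of spherical harmonics of degree $\kappa-\frac{n-2}{2}$ which vanish on the equator. On this space $P_0 = -\partial_t^2+\kappa^2$, and by the addition theorem
\begin{equation} \label{sup}
\norm{Y}_{L^\infty} \lesssim \kappa^{\frac{n-2}{2}}\norm{Y}_{L^2}, \qquad Y \in \cY_\kappa.
\end{equation}

Put $X_\sigma = e^{-\sigma t}L^2(\cC)$ and $X^2_\sigma = e^{-\sigma t}(H^2\cap H^1_0)(\cC)$. We invert $P_0$ by expanding in the $\cY_\kappa$, much as in \cite{KSaU}. If $\sigma \geq 0$ and $\sigma \notin \cK$, then $P_0: X^2_\sigma \to X_\sigma$ has a bounded inverse $G_0^\sigma$, as one sees by a Fourier transform in $t$. On $\cY_\kappa$ it is convolution with
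\begin{equation} \label{modes}
g_\kappa^\sigma(s) = \frac{e^{-\kappa\abs{s}} - 1_{\{\kappa<\sigma\}}e^{-\kappa s}}{2\kappa}.
\end{equation}
For $\sigma \in \cK+\frac12$ we have $e^{\sigma s}\abs{g^\sigma_\kappa(s)} \leq e^{-\abs{s}/2}/(2\sigma-1)$. When $\kappa<\sigma$ this uses that $\sinh(\kappa\abs{s})/\kappa$ increases with $\kappa$. By Young's inequality and a Neumann series, there is $\sigma_0 \in \cK+\frac12$ such that $P_j: X^2_\sigma \to X_\sigma$ has an inverse $G_j^\sigma$ for all $\sigma \in \cK+\frac12$ with $\sigma \geq \sigma_0$, and
\begin{equation} \label{resolvent}
\norm{G_j^\sigma F}_{X_\sigma} + \sup_t\,e^{\sigma t}\norm{G_j^\sigma F(t,\cdot\,)}_{L^2(S^{n-1}_+)} \lesssim \sigma^{-1}\norm{F}_{X_\sigma}.
\end{equation}
We call these $\sigma$ \emph{large weights}. The transpose of $G_j^\sigma$ is the inverse $G_j^{-\sigma}$ on $X_{-\sigma}$, which obeys the corresponding bound. The inverse $G_j^0$ on $X_0$ also exists. It is the Dirichlet Green operator of the ball, because the conformal change identifies $H^1_0(\cC)$ with $H^1_0(\Ball)$.

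\begin{lemma} \label{lem:decay}
Let $0<\sigma \notin \cK$. Suppose that $v \in H^2(\{t>0\})$, that $v = \partial_\nu v=0$ on $\partial\cC$ for large $t$, and that $e^{\sigma t}P_jv \in L^2(\{t>0\})$. Then $e^{\sigma t}v \in H^2(\{t>0\})$. The analogous statement holds at $t=-\infty$.
\end{lemma}

\begin{proof}
After a cutoff we may assume that $v$ is supported where $t$ is large, so that $v \in X^2_0$. Suppose that $v \in X_s^2$, where $0 \leq s<\sigma$ and $s \notin \cK$. Take $s' \notin \cK$ with $s<s' \leq \min(\sigma,s+2)$. By the decay of $V_j$ we have $P_0v \in X_s\cap X_{s'}$. Then \eqref{modes} gives
\[
v = G_0^sP_0v = G_0^{s'}P_0v + \sum_{s<\kappa<s'}e^{-\kappa t}Y_\kappa, \qquad Y_\kappa \in \cY_\kappa.
\]
Taking normal derivatives, we find that $\sum e^{(s'-\kappa)t}\partial_\nu Y_\kappa \in L^2(\partial\cC)$. So each $\partial_\nu Y_\kappa$ vanishes. A harmonic polynomial with zero Cauchy data on a hyperplane is zero, so $Y_\kappa=0$ and $v \in X^2_{s'}$. We reach $\sigma$ in finitely many steps.
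\end{proof}

\vspace{6pt}

\noindent \ref{sec:cgo}.2. {\bf Solutions with a pole at $p$.} Let $\sigma$ be a large weight. Let $L_\sigma$ be the space of functions with $\min(1,e^{\sigma t})u \in L^2(\cC)$. Let $\cM_j^\sigma$ be its closed subspace of $H^2_{\rm loc}$ solutions of $P_ju=0$ which vanish on $\partial\cC$. By elliptic estimates on slabs, their derivatives of order at most two also lie in $L_\sigma$.

The space $\cM_j^\sigma$ is finite dimensional. Indeed, let $\eta(t)$ be smooth, equal to $0$ for $t \leq 0$ and to $1$ for $t \geq 1$. If $u \in \cM_j^\sigma$, then $\eta u \in X_0^2$ and $(1-\eta)u \in X_\sigma^2$. Hence
\[
u = (G_j^0-G_j^\sigma)[P_j,\eta]u,
\]
and $u \mapsto [P_j,\eta]u$ is compact on $\cM_j^\sigma$.

The hypothesis on the data enters through the next lemma.

\begin{lemma} \label{lem:J}
For each $u \in \cM_1^\sigma$ there is a unique $w = Ju \in H^2_{\rm loc}(\cC)$ with
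\[
P_2w = Wu, \qquad w|_{\partial\cC}=0, \qquad \partial_\nu w|_{\Gamma_N\cap\cC}=0.
\]
It belongs to $L_\sigma$, and $P_2(u+Ju)=0$.
\end{lemma}

\begin{proof}
Uniqueness follows from Cauchy uniqueness. In particular $J$ is linear and does not depend on $\sigma$.

For $\ph \in C_c^\infty(\Gamma_D\cap\cC)$, let $u_j^\ph \in H^2(\cC)$ solve $P_ju=0$ with Dirichlet data $\ph$. We claim that $u$ lies in the closure of the functions $u_1^\ph$ in $L_\sigma$. Let $F$ in the dual space $X_0\cap X_{-\sigma}$ annihilate all of them, and put $v = G_1^0F$. Green's formula gives $\partial_\nu v=0$ on $\Gamma_D\cap\cC$. By Lemma \ref{lem:decay} at $-\infty$, we have $v \in X_0^2\cap X^2_{-\sigma}$. We may therefore integrate by parts, and
\[
\int Fu = \int (P_1v)u = \int vP_1u = 0.
\]
This proves the claim.

Choose $u_k = u_1^{\ph_k} \to u$ in $L_\sigma$. The differences $w_k = u_2^{\ph_k}-u_1^{\ph_k} \in X_0^2$ satisfy $P_2w_k = Wu_k$, and $\partial_\nu w_k=0$ on $\Gamma_N$ because the data agree. The operator
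\[
T = G_2^\sigma 1_{\{t<0\}} + G_2^0 1_{\{t>0\}}
\]
is a right inverse of $P_2$, continuous from $L_\sigma$ to $L_\sigma\cap H^2_{\rm loc}$. So $e_k = w_k-TWu_k$ belongs to $\cM_2^\sigma$. On a small ball in $\Gamma_N\cap\cC$, the functions $\partial_\nu e_k = -\partial_\nu TWu_k$ converge in $L^2$. This normal derivative is injective on the finite dimensional space $\cM_2^\sigma$, so $e_k$ converges. Hence $w_k$ converges in $L_\sigma\cap H^2_{\rm loc}$, and the limit is the required function.
\end{proof}

For $\kappa \in \cK$ with $\kappa>\sigma_0$, put $a = \kappa-\frac12$ and $b = \kappa+\frac12$. For $Y \in \cY_\kappa$ define the CGO solutions of the first equation
\[
u_Y = (1-G_1^aV_1)(e^{-\kappa t}Y) \in \cM_1^b, \qquad v_Y = (1-G_1^{-b}V_1)(e^{\kappa t}Y).
\]
They are well defined by the decay of $V_1$.

\begin{lemma} \label{lem:cgo}
On compact subsets of $\cC$, uniformly in $\kappa$ and in $Y$ with $\norm{Y}_{L^2}=1$,
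\[
\abs{u_Y} \lesssim \kappa^{\frac{n-2}{2}}e^{-\kappa t}, \qquad \abs{v_Y} \lesssim \kappa^{\frac{n-2}{2}}e^{\kappa t}, \qquad \abs{Ju_Y} \lesssim \kappa^{\frac{n-3}{2}}e^{-\kappa t}.
\]
\end{lemma}

\begin{proof}
Let $h$ vanish on $\partial\cC$. The local boundedness estimate on the ball $B_z \subset \cC$ of radius $1/\kappa$ about $z$ reads
\[
\abs{h(z)} \lesssim \kappa^{n/2}\norm{h}_{L^2(B_z)} + \kappa^{-2}\norm{P_jh}_{L^\infty(B_z)}.
\]
Suppose that for $t$ in a bounded interval,
\begin{equation} \label{twobounds}
\norm{h(t,\cdot\,)}_{L^2} \lesssim \kappa^{-1}e^{-\kappa t}, \qquad \abs{P_jh} \lesssim \kappa^{\frac{n-2}{2}}e^{-\kappa t}.
\end{equation}
Then $\norm{h}_{L^2(B_z)} \lesssim \kappa^{-3/2}e^{-\kappa t(z)}$, and so $\abs{h} \lesssim \kappa^{(n-3)/2}e^{-\kappa t}$.

By \eqref{sup} and \eqref{resolvent}, the function $h = u_Y-e^{-\kappa t}Y$ satisfies \eqref{twobounds} with $j=1$. This proves the first bound, and the second is proved in the same way.

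Next, $Wu_Y$ is bounded in $X_b$ uniformly in $\kappa$, since $W = O(e^{-2\abs{t}})$. We know that $Ju_Y \in L_b$, and Lemma \ref{lem:decay} at $+\infty$ shows that $Ju_Y \in X_b^2$. Therefore $Ju_Y = G_2^bWu_Y$. By \eqref{resolvent} and the first bound, $h = Ju_Y$ satisfies \eqref{twobounds} with $j=2$.
\end{proof}

\vspace{6pt}

\noindent \ref{sec:cgo}.3. {\bf The mixed kernel.} We expand $G_1$ in CGO solutions and apply $1+J$ to each term.

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
On compactly supported functions, the identities $(1-G_1^aV_1)G_0^a = G_1^a$ and $G_0^b(1-V_1G_1^b) = G_1^b$ give
\[
G_1^a-G_1^b = (1-G_1^aV_1)(G_0^a-G_0^b)(1-V_1G_1^b).
\]
By \eqref{modes}, this operator has the kernel $(2\kappa)^{-1}\sum_Yu_Y(y)v_Y(x)$, where $Y$ runs over a real orthonormal basis of $\cY_\kappa$.

The operator $G_1^0-G_1^{\sigma_0}$ takes values in $\cM_1^{\sigma_0}$. So it has a kernel $\sum_{i=1}^mu_i(y)v_i(x)$, where the $u_i$ form a basis of that space. Its transpose is $G_1^0-G_1^{-\sigma_0}$, so the $v_i$ also solve the first equation and vanish on $\partial\cC$.

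If $F$ is compactly supported in $\{t<s\}$, then \eqref{resolvent} shows that $G_1^\sigma F \to 0$ in $L^2(\{t>s\})$ as $\sigma \to \infty$. Summing the telescoping series, we obtain for $t(x)<t(y)$
\[
G_1(y,x) = \sum_{i=1}^mu_i(y)v_i(x) + \sum_{\kappa>\sigma_0}\frac{1}{2\kappa}\sum_Yu_Y(y)v_Y(x).
\]
Define
\[
K(y,x) = G_1(y,x) + \sum_{i=1}^m(Ju_i)(y)v_i(x) + \sum_{\kappa>\sigma_0}\frac{1}{2\kappa}\sum_Y(Ju_Y)(y)v_Y(x).
\]
Lemma \ref{lem:cgo} bounds the norms of the linear functionals $Y \mapsto (Ju_Y)(y)$ and $Y \mapsto v_Y(x)$ on $\cY_\kappa$. With $d = t(y)-t(x)$, the Cauchy--Schwarz inequality gives, on compact sets,
\[
\abs{K-G_1} \lesssim 1+\sum_\kappa\kappa^{n-\frac72}e^{-\kappa d} \lesssim d^{\frac52-n}.
\]
This is (iv). Both series converge locally uniformly in $\{d>0\}$, at a geometric rate. By elliptic estimates for the factors, they can be differentiated once in each variable up to the boundary. Properties (i) and (ii) then follow term by term from Lemma \ref{lem:J}. Multiplying by $(\omega(x)\omega(y))^{-(n-2)/2}$ takes us back to the ball and preserves these three properties.

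For (iii), fix $x \in \Gamma_D\cap\cC$. The function $y \mapsto \partial_{\nu_x}(K-G_2)(y,x)$ solves the second equation in the connected set $\{t>t(x)\}$ and vanishes on $\partial\Ball$. By (ii), its normal derivative near $p'$ is $\partial_{\nu_y}\partial_{\nu_x}(G_1-G_2)$, which is zero because the data agree. So it vanishes by Cauchy uniqueness.
\end{proof}

\section{The convex hull criterion} \label{sec:ball}

We keep the assumptions of Section \ref{sec:cgo} and now vary $p$ and $p'$. For $y \in \Ball$, $x \in \overline{\Ball}$ and $z \in \partial\Ball$ put $F(z) = \abs{x-z}/\abs{y-z}$. Then
\begin{equation} \label{order}
t_{p,p'}(x)<t_{p,p'}(y) \quad \Longleftrightarrow \quad F(p)<F(p').
\end{equation}

\begin{lemma} \label{lem:glue}
The kernels $K_{p,p'}$ agree wherever two of them are defined.
\end{lemma}

\begin{proof}
By continuity we may take $x,y \in \Ball$. The level sets of $t_{p,p'}$ are spheres or planes orthogonal to $\partial\Ball$. So its sublevel and superlevel sets in $\Ball$ are convex for the hyperbolic metric, and the intersection of two such sets is connected.

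Consider two kernels with the same $p'$, and fix $x$. As functions of $y$ they solve the same equation in a connected set which contains all points of $\Ball$ near $p'$. They have the same Cauchy data near $p'$ by (i) and (ii), so they agree. Likewise two kernels with the same $p$ agree, by (i) and (iii).

In general, suppose that $F(p_1)<F(p_1')$ and $F(p_2)<F(p_2')$. We may assume that $F(p_1') \leq F(p_2')$. Then $F(p_1)<F(p_2')$, and at $(y,x)$ we have $K_{p_1,p_1'} = K_{p_1,p_2'} = K_{p_2,p_2'}$.
\end{proof}

\begin{lemma} \label{lem:cover}
Suppose that the convex hulls of $\Gamma_D$ and $\Gamma_N$ meet, and let $y \in \Ball$. For every $x \in \overline{\Ball}\setminus\{y\}$, some $K_{p,p'}$ is defined at $(y,x)$. Moreover, there are $\gamma>0$ and finitely many pairs $(p,p')$ such that, for each $x$ near $y$, one of these pairs satisfies
\[
t_{p,p'}(y)-t_{p,p'}(x) \geq \gamma\abs{x-y}.
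\]
\end{lemma}

\begin{proof}
First, no affine function $\ell \not\equiv 0$ satisfies $\ell \geq 0$ on $\Gamma_D$ and $\ell \leq 0$ on $\Gamma_N$. Such an $\ell$ would take both signs on the sphere, and hence near each of its zeros on the sphere. It would then be positive on $\Gamma_D$ and negative on $\Gamma_N$, and the hulls would be disjoint.

Suppose that $F(p) \geq F(p')$ for all $p \in \Gamma_D$ and $p' \in \Gamma_N$, and put $k = \inf_{\Gamma_D}F^2$. On the unit sphere,
\[
\abs{x-z}^2-k\abs{y-z}^2 = 1+\abs{x}^2-k(1+\abs{y}^2)-2z\cdot(x-ky)
\]
is an affine function of $z$ with the signs just excluded, so it is zero. Thus $x=ky$ and $(1-k)(1-k\abs{y}^2)=0$. This means that $x=y$ or $\abs{x}>1$. So for $x \in \overline{\Ball}\setminus\{y\}$ some pair satisfies \eqref{order}. Moving $p$ and $p'$ slightly ensures that neither equals $x$.

For the second assertion let $e$ be a unit vector, and put $f(z) = e\cdot(y-z)/\abs{y-z}^2$. Then $e\cdot\nabla t_{p,p'}(y) = f(p)-f(p')$. Suppose that this is nonnegative for all pairs. As before, for some $k$ the affine function
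\[
e\cdot(y-z)-k\abs{y-z}^2 = e\cdot y-k(1+\abs{y}^2)-z\cdot(e-2ky)
\]
on the sphere is zero. Then $e=2ky$ and $k(\abs{y}^2-1)=0$, which is impossible. So for every $e$ some pair has $e\cdot\nabla t_{p,p'}(y)<0$. Compactness of the set of directions and Taylor's formula finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}(a)]
By the two lemmas, the kernels $K_{p,p'}$ define a single function $K(y,x)$ for $y \in \Ball$ and $x \in \overline{\Ball}\setminus\{y\}$. Fix $y$ and put $h = K(y,\cdot\,)-G_1(y,\cdot\,)$. Then $(-\Delta+q_1)h=0$ away from $y$, and $h=0$ on $\partial\Ball$. By (iv) and Lemma \ref{lem:cover},
\[
\abs{h(x)} \lesssim \abs{x-y}^{\frac52-n}
\]
near $y$. Thus $\eps^{-2}\int_{\abs{x-y}<\eps}\abs{h}\,dx \to 0$ as $\eps \to 0$. Cutting off test functions at scale $\eps$ shows that $h$ solves the equation across $y$. By elliptic regularity and uniqueness for the Dirichlet problem, $h=0$.

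So $K=G_1$. By (i), $G_1(\,\cdot\,,x)$ then solves both equations away from $x$, and
\[
(q_1(y)-q_2(y))\,G_1(y,x) = 0 \quad \text{for almost every } y.
\]
For each $x \in \Ball$ we have $\abs{G_1(y,x)} \to \infty$ as $y \to x$. Hence $q_1=q_2$ near every point of $\Ball$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}(c)]
Apply Proposition \ref{prop:kernel} with $\Gamma_D = \Gamma_1$ and $\Gamma_N = \Gamma_2\cup\Gamma_3$, choosing $p' \in \Gamma_3$. The proof of (iii) only used that the data agree for a source at $x$ and receivers near $p'$. So (iii) also holds for $x \in \Gamma_2$. For $x,y \in \Gamma_2$ with $t(x)<t(y)$ we obtain
\[
\partial_{\nu_y}\partial_{\nu_x}G_2 = \partial_{\nu_y}\partial_{\nu_x}K = \partial_{\nu_y}\partial_{\nu_x}G_1.
\]
So if $\Gamma'$ is a ball in $\Gamma_2$, then $Z$ meets $\Gamma'\times\Gamma'$. Also $\Gamma' \subset Z_D\cap Z_N$. By Theorem \ref{thm:ucp}(a) and Lemma \ref{lem:diag}, the data agree on $(\Gamma',\Gamma')$. Part (a) now gives $q_1=q_2$.
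\end{proof}

The counterexample uses the idea of \cite{DKN2} that data on opposite ends of a cylinder see only spectral data of a one dimensional potential. Here the cylinder is the conformal model of the ball itself.

\begin{proof}[Proof of Theorem \ref{thm:ball}(b)]
There are a unit vector $e$ and numbers $-1<\alpha<\beta<1$ such that $e\cdot x>\beta$ on $\Gamma_D$ and $e\cdot x<\alpha$ on $\Gamma_N$. Use the cylinder of Section \ref{sec:cgo}.1 with $p=e$ and $p'=-e$. These points need not lie in the measurement sets. On the sphere $t$ is a strictly decreasing function of $e\cdot x$. So there are $t_-<t_+$ with $t<t_-$ on $\Gamma_D$ and $t>t_+$ on $\Gamma_N$.

Take a nonzero $V_1 \in C_c^\infty((t_-,t_+))$ with $V_1 \geq 0$. Put $V_2(t) = V_1(t-s)$, where $s \neq 0$ is so small that $V_2$ is supported in the same interval. The potentials
\[
q_j(x) = \omega(x)^{-2}\,V_j(t(x))
\]
are distinct and nonnegative. They are smooth on $\overline{\Ball}$, since they vanish near $\pm e$.

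For $\kappa \in \cK$ let $f_j^\pm$ solve $-f''+(\kappa^2+V_j)f=0$, with $f_j^+ = e^{-\kappa t}$ for $t \geq t_+$ and $f_j^- = e^{\kappa t}$ for $t \leq t_-$. Let $\mathcal{W}_j = f_j^+(f_j^-)'-(f_j^+)'f_j^-$. For $t'<t_-$ and $t>t_+$, the kernel of $G_j^0$ on $\cY_\kappa$ is $e^{-\kappa(t-t')}/\mathcal{W}_j$. Since $f_2^\pm(t) = e^{\mp\kappa s}f_1^\pm(t-s)$, we have $\mathcal{W}_1 = \mathcal{W}_2$ for every $\kappa$. Hence $G_1(y,x) = G_2(y,x)$ whenever $t(x)<t_-$ and $t(y)>t_+$. Taking normal derivatives in both variables shows that the data agree on $(\Gamma_D,\Gamma_N)$.
\end{proof}

\end{document}
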